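\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[left=2cm,right=2cm,top=2cm,height=250mm]{geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Dt{\partial_t}
\def\eb{\varepsilon}
\def\M{\mathcal M}
\def\W{\mathcal W}
\def\H{\mathcal H}
\def\L{\mathcal L}
\def\Div{\operatorname{div}}
\def\wt{\widetilde}

\begin{document}
\title[Measure driven Navier--Stokes equations]{Well-posedness and uniform stability for measure driven Navier--Stokes equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional vorticity equation is globally well-posed when the initial vorticity and the curl of the external force are arbitrary finite signed measures. The solution is a Lipschitz function of these measures, uniformly for all times, and the Lipschitz constant depends on their total variations only. We also obtain stability in weak norms of Kantorovich type and a uniform estimate for the convergence to the Oseen vortex.
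\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s.i}
We consider the forced Navier--Stokes system in the plane, written for the vorticity:
\begin{equation}\label{eq}
\Dt\omega+\Div(u\omega)-\Delta\omega=\mu,\qquad u=K*\omega,\qquad \omega\big|_{t<0}=0.
\end{equation}
Here $K(x)=x^\perp/(2\pi|x|^2)$ is the Biot--Savart kernel, the viscosity equals one, and $\mu$ is a finite signed Borel measure on $\Pi:=[0,\infty)\times\R^2$. An initial vorticity $\xi$ corresponds to the summand $\delta_0(t)\otimes\xi$ of $\mu$, and the rest of $\mu$ is the curl of the body force. This setting covers point vortices and vortex sheets created at arbitrary moments, sources of vorticity moving along curves, and body forces of class $L^1(\R_+;BV(\R^2))$.

The choice of this class is dictated by the a priori estimate
\begin{equation}\label{0.mass}
\|\omega(t)\|\le|\mu|([0,t)\times\R^2),
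\end{equation}
where $\|\cdot\|$ is the total variation norm. Both sides are invariant under the Navier--Stokes scaling. Thus, the problem is critical, and $\|\mu\|$ plays the role of the Reynolds number.

Much is known in the unforced case $\mu=\delta_0\otimes\xi$. Solutions were constructed by Cottet \cite{Co} and by Giga, Miyakawa and Osada \cite{GMO}, and uniqueness for data with small atomic part was shown in \cite{GMO,Ka}. A single atom of any size was treated by Gallay and Wayne \cite{GW}, see also \cite{GGL}. They proved that $\xi=\alpha\delta_0$ generates only the Oseen vortex
$$
\alpha G_t(x),\qquad G_t(x):=(4\pi t)^{-1}e^{-|x|^2/4t},
$$
and that these vortices attract all solutions with integrable vorticity. Uniqueness for an arbitrary finite measure $\xi$ is the theorem of Gallagher and Gallay \cite{GG}; for uniqueness of distributional solutions see \cite{BRZ}. The strongest stability result known to us is due to Bedrossian and Masmoudi \cite{BM}. It states that the solution map $\xi\mapsto S(t)\xi$ is Lipschitz in total variation near each measure $\xi$, on a short time interval. The neighbourhood, the interval and the Lipschitz constant all depend on $\xi$.

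This dependence comes from the method, which separates the large atoms of $\xi$ and stops before they start to interact. It is a real obstacle for the forced problem. The atoms of $\mu$ may be dense in time, so there may be no interval on which the solution is unforced or even bounded, and an estimate which depends on the fine structure of the data cannot be iterated. As far as we know, two questions have remained open: is \eqref{eq} well-posed for all finite measures $\mu$, and is the sensitivity of the flow controlled, for all times, by the total variation alone? Our first result answers both.

\begin{theorem}\label{Th0.wp}
For every finite signed measure $\mu$ on $\Pi$, problem \eqref{eq} has a global weak solution in the sense of Definition \ref{Def.sol}. It is unique on every interval $[0,T)$, satisfies \eqref{0.mass}, and belongs to $L^2(0,T;L^q)$ for all $T<\infty$ and $1\le q<2$. Any two such solutions obey
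\begin{equation}\label{0.lip}
\sup_{t\ge0}\|\omega(t)-\wt\omega(t)\|\le Q(\|\mu\|+\|\wt\mu\|)\,\|\mu-\wt\mu\|,
\end{equation}
where $Q$ is a monotone function which does not depend on $\mu$ and $\wt\mu$.
\end{theorem}

The main step concerns the unforced equation. For $\gamma\in(0,1)$ and $r>0$, we put
\begin{equation}\label{0.N}
N_r(\nu):=\sup_{\varphi\in\H_r}\int\varphi\,d\nu,\qquad
\H_r:=\Big\{\varphi:\ |\varphi|\le1,\ \ |\varphi(x)-\varphi(y)|\le\big(|x-y|/r\big)^\gamma\Big\}.
\end{equation}
This norm does not exceed $\|\nu\|$, and it is insensitive to displacements much shorter than $r$.

\begin{theorem}\label{Th0.weak}
For every $\gamma\in(0,1)$ there is a monotone function $Q_\gamma$ such that
\begin{equation}\label{0.weak}
\|S(t)\xi-S(t)\wt\xi\|\le Q_\gamma(\|\xi\|+\|\wt\xi\|)\,N_{\sqrt t}(\xi-\wt\xi)
\end{equation}
for all $t>0$ and all finite signed measures $\xi$, $\wt\xi$ on $\R^2$.
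\end{theorem}

We call \eqref{0.weak} the mass-to-Lipschitz estimate. Its proof is based on the distribution of distances between pairs of points of $|\xi|+|\wt\xi|$. This distribution has finite mass, so it is small on most ranges of scales. While $\sqrt t$ runs through such a range, the flow consists of well separated, almost Gaussian vortices and a weak diffuse background. We show that perturbations grow there by a bounded factor, however long the range is. The number of the remaining dyadic scales is bounded in terms of the total variation, see Sections \ref{s.cl} and \ref{s.lip}. The splitting of the solution by means of the fundamental solution is taken from \cite{GG}. The relative entropy and the cancellations in the Gaussian weighted space are taken from \cite{GW}.

To pass to the forced equation, we replace $\mu$ by finitely many impulses and write the solution as a telescoping sum of unforced solutions. This discrete form of the nonlinear Duhamel (Alekseev--Gr\"obner) formula was used by Savostianov and Zelik \cite{SZ} to get a priori bounds for the measure driven quintic wave equation. Here we have to compare two forced solutions, so we combine it with a uniform bound for the second differences of $S(t)$, see Section \ref{s.f}.

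Finally, in Section \ref{s.as} we describe the long-time behaviour.

\begin{theorem}\label{Th0.os}
Let $\omega$ solve \eqref{eq}, let $\alpha:=\mu(\Pi)$ and let $\gamma\in(0,1)$. Then, for a monotone function $Q_\gamma$ and all $t>0$,
\begin{equation}\label{0.os}
\|\omega(t)-\alpha G_t\|\le Q_\gamma(\|\mu\|)\int_\Pi\min\Big\{1,\Big(\frac{s+|y|^2}t\Big)^{\gamma/2}\Big\}\,d|\mu|(s,y).
\end{equation}
In particular, every solution converges to the Oseen vortex of circulation $\alpha$.
\end{theorem}

For unforced flows, the convergence is due to \cite{GW}, and Gallay and Rodrigues \cite{GR} estimated the time which well localized data need to approach the vortex. Estimate \eqref{0.os} allows forcing and requires no sign, regularity or localization of $\mu$.

\section{Function spaces and preliminaries}\label{s.p}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$ and $\M$ for the space of finite signed measures on $\R^2$. We put $\mu_I:=\mu(I\times\cdot)\in\M$ for an interval $I$. The exponent $\gamma\in(0,1)$ is fixed and $\theta:=(1+\gamma)/2$, so that $\gamma<\theta<1$. The number $M\ge1$ is a bound for the total variations involved. Unless indicated otherwise, constants $C$ depend only on $M$ and $\gamma$.

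By \eqref{0.N}, the function $r\mapsto N_r(\nu)$ is non-increasing, $r\mapsto r^\gamma N_r(\nu)$ is non-decreasing, and $N_r(\nu)\to\|\nu\|$ as $r\to0$. Let $\rho_\eb$ be a non-negative radial mollifier supported in the disc of radius $\eb$. Then
\begin{equation}\label{1.mol}
N_r(\rho_\eb*\nu)\le N_r(\nu),\qquad N_r(\rho_\eb*\nu-\nu)\le(\eb/r)^\gamma\|\nu\|,
\end{equation}
and every $\varphi\in\H_r$ satisfies
\begin{equation}\label{1.grad}
\|\nabla\rho_\eb*\varphi\|_\infty\le C\eb^{\gamma-1}r^{-\gamma},\qquad
\|\nabla e^{t\Delta}\varphi\|_\infty\le Ct^{(\gamma-1)/2}r^{-\gamma}.
\end{equation}
We will use the following properties of the Biot--Savart law:
\begin{equation}\label{1.bs}
\|K*f\|_4\le C\|f\|_{4/3},\qquad \|K*f\|^2_\infty\le C\|f\|_1\|f\|_\infty,\qquad \int f\,x\cdot(K*f)\,dx=0.
\end{equation}
The last one holds if $(1+|x|)f\in L^{4/3}$. It follows by symmetrization from $(x-y)\cdot K(x-y)=0$.

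\begin{Def}\label{Def.sol}
A function $\omega$ is a \emph{weak solution} of \eqref{eq} on $[0,T)$ if
$$
\omega\in L^\infty(0,T;L^1)\cap L^2(0,T;L^q)\quad\text{for some }q>4/3,
$$
and its extension by zero to $t<0$ satisfies \eqref{eq} in the sense of distributions on $(-\infty,T)\times\R^2$. It is \emph{global} if this holds for all $T<\infty$.
\end{Def}
By interpolation we may assume that $q<2$, and \eqref{1.bs} gives $u\omega\in L^1((0,T)\times\R^2)$. We always choose the representative for which
\begin{equation}\label{1.rep}
\omega(t)=\mu_{[0,t)}+\int_0^t\big(\Delta\omega-\Div(u\omega)\big)\,ds
\end{equation}
holds for every $t$. It is left-continuous as a distribution. Hence $\omega(t)\in\M$ and $\|\omega(t)\|\le\|\omega\|_{L^\infty(0,T;L^1)}$ for all $t<T$.

Let $\W:=\bigcap_kW^{k,1}(\R^2)$. For $\xi\in\W$ the unforced equation has a unique global classical solution $\omega(t)=S(t)\xi$, see e.g. \cite{BA}. By standard parabolic regularity, it is smooth in $t\ge0$ with values in $\W$, and it stays bounded in $\W$ for $t\in[0,1]$ when $\xi$ varies in a bounded subset of $\W$. Until Section \ref{s.f} we deal only with these smooth solutions.

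We denote by $\Gamma(t,s)$ the evolution operator of the linear equation $\Dt f+u\cdot\nabla f=\Delta f$ and by $\Gamma(t,x;s,y)$ its kernel. For any bounded divergence free drift, the kernel is positive, has unit integral in $x$ and in $y$, and satisfies the Nash estimate
\begin{equation}\label{1.nash}
\|\Gamma(t,s)f\|_p\le C(t-s)^{-1+1/p}\|f\|_1,\qquad 1\le p\le\infty,
\end{equation}
with an absolute constant, see \cite{CL}. In particular, if $\|\xi\|\le M$, then
\begin{equation}\label{1.apr}
\|\omega(t)\|\le\|\xi\|,\qquad t^{1/4}\|\omega(t)\|_{4/3}+t^{1/2}\|u(t)\|_\infty\le C.
\end{equation}
The next result is due to Carlen and Loss \cite{CL} and Osada \cite{Os}; see \cite[Section 2.1]{GG} for this formulation.

\begin{theorem}\label{Th.Gamma}
Let $u=K*S(t)\xi$, where $\xi\in\W$ and $\|\xi\|\le M$. Then, for every $\beta\in(0,1)$ and $0\le s<t$,
\begin{equation}\label{1.gauss}
\Gamma(t,x;s,y)\le\frac{C_\beta}{t-s}\exp\Big(-\beta\frac{|x-y|^2}{4(t-s)}\Big).
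\end{equation}
Moreover, there is $\kappa=\kappa(M)\in(0,\frac12)$ such that $|\Gamma(t,x;s,y)-\Gamma(t,x;s,y')|\le C|y-y'|^{2\kappa}$ whenever $t-s=1$.
\end{theorem}
The assumptions are scale invariant. Rescaling, taking the geometric mean of the two estimates and integrating in $x$, we get
\begin{equation}\label{1.hold}
\|\Gamma(t,\cdot;s,y)-\Gamma(t,\cdot;s,y')\|_1\le C\big(|y-y'|/\sqrt{t-s}\big)^\kappa.
\end{equation}

We now introduce the self-similar variables centred at a point $z$:
$$
X=\frac{x-z}{\sqrt t},\qquad\tau=\log t.
$$
Passing to these variables, we multiply vorticities by $t$ and velocities by $\sqrt t$. The $L^1$-norm of a vorticity $f$ is then preserved, while $t^{1/4}\|f\|_{4/3}$ and $t^{1/4}\|K*f\|_4$ become the plain $L^{4/3}$ and $L^4$ norms. Accordingly, we put
$$
\|f\|_{(t)}:=\|f\|_1+t^{1/4}\|f\|_{4/3}.
$$
Let $G:=G_1$ and $V^G:=K*G$. Then $X\cdot V^G=0$, and the heat equation turns into $\partial_\tau f=\L f$, where $\L f:=\Div(G\nabla(f/G))$. We will use the Hilbert space $Y$ and the Dirichlet form $D$ given by
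$$
\|\Sigma\|_Y^2:=\int G^{-1}\Sigma^2\,dX,\qquad D(\Sigma):=\int G\,|\nabla(\Sigma/G)|^2\,dX.
$$
Note that $G^{3/4}\in Y$ and $\|\Sigma\|_1+\|(1+|X|)\Sigma\|_{4/3}\le C\|\Sigma\|_Y$. If $\int\Sigma\,dX=0$, then
\begin{equation}\label{1.poin}
\|\Sigma\|_Y^2\le2D(\Sigma),\qquad\|\,|X|\Sigma\|_Y^2\le32D(\Sigma).
\end{equation}
The first bound is the Gaussian Poincar\'e inequality. The second one follows from it if we test the identity $\Div(XG)=(2-|X|^2/2)G$ with $(\Sigma/G)^2$.

\begin{lemma}\label{Lem.en}
Let $U$ be bounded and divergence free, let $\Phi\in L^\infty(\tau_1,\tau_2;Y)$, and let $\Sigma\in L^\infty(\tau_1,\tau_2;L^2)$ solve
$$
\partial_\tau\Sigma+\Div(U\Sigma)=\L\Sigma-\Div\Phi,\qquad\Sigma(\tau_1)\in Y,\quad\int\Sigma(\tau_1)\,dX=0.
$$
Then $\Sigma\in C([\tau_1,\tau_2];Y)$, its mean stays zero, and
\begin{equation}\label{1.en}
\frac12\frac d{d\tau}\|\Sigma\|_Y^2+D(\Sigma)=\frac14\int G^{-1}\Sigma^2\,U\cdot X\,dX+\int\Phi\cdot\nabla(\Sigma/G)\,dX.
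\end{equation}
If $|U-\alpha V^G|\le\delta(1+|X|)$ for some $\alpha\in\R$, then the first integral term does not exceed $C_0\delta D(\Sigma)$, where $C_0$ is an absolute constant.
\end{lemma}
\begin{proof}
In terms of $g=\Sigma/G$, this is a parabolic equation whose form is bounded and satisfies the G\aa rding inequality on $H^1(G\,dX)$. It has a variational solution, which coincides with $\Sigma$ by uniqueness in $L^2$. Testing with $g$ and using $\nabla G=-XG/2$, we get \eqref{1.en}. The last assertion follows from $X\cdot V^G=0$ and \eqref{1.poin}.
\end{proof}

\section{The unforced equation: clusters of vorticity}\label{s.cl}
In this section we show that, apart from a bounded number of scales, every solution is close to a system of distant Oseen vortices. We begin with an elementary fact about measures.

Let $\lambda\ge0$ be a measure on $\R^2$ with $\|\lambda\|\le M$, and let $\eb\in(0,1)$. An interval $(a,b)$, $0\le a<b\le\infty$, is called a \emph{gap} if
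$$
(\lambda\otimes\lambda)\{(y,y'):\ a<|y-y'|<b\}\le\eb^2.
$$
A subinterval of a gap is again a gap. Given a gap, we call a point $z$ \emph{heavy} if $\lambda(\bar B(z,a))>\eb$, where $\bar B$ denotes the closed disc.

\begin{lemma}\label{Lem.gap}
1. There are $0=a_0<a_1<\dots<a_J=\infty$, with $J\le1+M^2\eb^{-2}$, such that every $(a_{k-1},a_k)$ is a gap.

2. Let $(a,b)$ be a gap with $b>12a$. Then there are heavy points $z_1,\dots,z_n$, $n\ge0$, with mutual distances at least $b/2$, which have the following property. Put $B_i:=\bar B(z_i,3a)$, and let $\lambda_0$ be the restriction of $\lambda$ to $B_0:=\R^2\setminus\bigcup_{i\ge1}B_i$. Then $\lambda_0(B)\le2\eb$ for every open disc $B$ of radius at most $b/2$. Any prescribed heavy point may be taken as $z_1$.
\end{lemma}
\begin{proof}
Define $a_k$ as the largest $b$ for which $(a_{k-1},b)$ is a gap. If $a_k<\infty$, then the pairs with distance in $(a_{k-1},a_k]$ have measure at least $\eb^2$. This proves the first part.

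For the second part, take a maximal $b/2$-separated family of heavy points. It is finite, since the discs $\bar B(z_i,a)$ are disjoint. Any heavy point $z$ satisfies $|z-z_i|<b/2$ for some $i$. If $|z-z_i|>3a$, then all distances between $\bar B(z,a)$ and $\bar B(z_i,a)$ lie in $(a,b)$, and these pairs have measure greater than $\eb^2$. This is impossible, so $B_0$ contains no heavy points. Splitting the pairs in $B\times B$ according to whether their distance exceeds $a$, we get $\lambda_0(B)^2\le\eb\lambda_0(B)+\eb^2$. Hence $\lambda_0(B)\le2\eb$.
\end{proof}

The discs $B_1,\dots,B_n$ are disjoint, and we refer to them as \emph{clusters}. Let $\xi\in\W$ satisfy $|\xi|\le\lambda$. Then $\omega(t)=S(t)\xi$ splits as follows:
\begin{equation}\label{2.split}
\omega=\sum_{i=0}^n\omega_i,\qquad\omega_i(t):=\Gamma(t,0)(\xi\chi_{B_i}).
\end{equation}
For $i\ge1$ we put $\alpha_i:=\int_{B_i}\xi\,dx$ and $m_i:=\lambda(B_i)$, so that $|\alpha_i|\le m_i$ and $\sum_im_i\le M$. We denote by $\Omega_i$ and $U$ the functions $\omega_i$ and $u$ in the self-similar variables centred at $z_i$.

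\begin{prop}\label{Prop.str}
For every $\delta\in(0,1)$ there are $\eb\in(0,1)$ and $R\ge4/\delta$, depending only on $M$ and $\delta$, with the following property. Let $(a,b)$ be a gap, where either $a>0$ or $\lambda$ has no atoms. Then, for all $t>0$ such that
\begin{equation}\label{2.good}
Ra\le\sqrt t\le b/R,
\end{equation}
and all $i\ge1$, we have $|\Omega_i|\le Cm_iG^{3/4}$ and
\begin{equation}\label{2.str}
t^{1/4}\|\omega_0\|_{4/3}\le\delta,\qquad
\|G^{-1/2}(\Omega_i-\alpha_iG)\|_4\le\delta m_i,\qquad
|U-\alpha_iV^G|\le\delta(1+|X|).
\end{equation}
\end{prop}
\begin{proof}
If \eqref{2.good} holds for some $t$, then $b>12a$, so Lemma \ref{Lem.gap} applies. The constants in this proof are independent of $\eb$, $R$ and $n$. We put $\eta:=\eb^{1/2}+R^{-\kappa/4}$.

\emph{Step 1. The diffuse part.} Let $\sqrt t\le b/2$. Covering the plane by a lattice of discs of radius $\sqrt t$ and using \eqref{1.gauss}, we get $\|\omega_0\|_\infty\le C\eb/t$. Since $\|\omega_0\|_1\le M$, it follows that
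\begin{equation}\label{2.dif}
t^{1/4}\|\omega_0\|_{4/3}\le C\eb^{1/4},\qquad t^{1/2}\|K*\omega_0\|_\infty\le C\eb^{1/2}.
\end{equation}
If $a=0$, there are no heavy points and nothing else is to be proved. So, let $a>0$.

\emph{Step 2. Interaction of clusters.} Let $a\le\sqrt t\le b/R$. Estimate \eqref{1.gauss} with $\beta=7/8$ gives $|\Omega_j|\le Cm_jG^{3/4}$. Consequently, $|K*\omega_j(x)|\le Cm_j/(\sqrt t+|x-z_j|)$. In the variables centred at $z_i$, $i\ne j$, the velocity of the $j$th cluster is therefore bounded by
$$
\frac{Cm_j}{1+(R/2-|X|)_+}\le\frac{Cm_j}R(1+|X|).
$$
Summing over $j$ and using \eqref{2.dif}, we obtain
\begin{equation}\label{2.other}
|U-K*\Omega_i|\le C\eta(1+|X|).
\end{equation}

\emph{Step 3. Each cluster becomes Gaussian.} Let $f$ be the kernel $\Gamma(t,\cdot;0,z_i)$ in the variables centred at $z_i$. It is a probability density, $f\le CG^{3/4}$, and $\partial_\tau f+\Div(Uf)=\L f$. Assume that $R^{1/2}a\le\sqrt t\le b/R$. By \eqref{1.hold} and \eqref{1.bs},
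\begin{equation}\label{2.one}
\|\Omega_i-\alpha_if\|_1\le Cm_iR^{-\kappa/2},\qquad\|K*(\Omega_i-\alpha_if)\|_\infty\le Cm_iR^{-\kappa/4}.
\end{equation}
Hence $U=\alpha_iK*f+U'$, where $|U'|\le C\eta(1+|X|)$. Put $g=f/G$ and consider the relative entropy $E:=\int g\log g\,G\,dX$. The upper bound for $f$ gives $0\le E\le C$. Moreover,
$$
\frac{dE}{d\tau}=-\int\frac{|\nabla g|^2}g\,G\,dX+\frac12\int f\,U\cdot X\,dX\le-E+C\eta.
$$
Here we have used the Gaussian logarithmic Sobolev inequality, and the term $\alpha_iK*f$ has dropped out by the last identity in \eqref{1.bs}. To justify the computation, one first replaces $g\log g$ by $(g+\sigma)\log(g+\sigma)$, integrates in $\tau$ and lets $\sigma\to0$.

We integrate this inequality starting from $t=Ra^2$. For $t$ as in \eqref{2.good}, this gives $E\le C/R+C\eta\le C\eta$. By the Csisz\'ar--Kullback inequality and \eqref{2.one}, the function $H_i:=\Omega_i-\alpha_iG$ satisfies $\|H_i\|_1\le Cm_i\eta^{1/2}$. Since also $|H_i|\le Cm_iG^{3/4}$, we conclude that
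$$
\|G^{-1/2}H_i\|_4^4\le\|H_i\|_1\sup_X|H_i|^3G^{-2}\le Cm_i^4\eta^{1/2},\qquad\|K*H_i\|_\infty\le Cm_i\eta^{1/4}.
$$
Together with \eqref{2.dif} and \eqref{2.other}, this proves \eqref{2.str} with $C\eta^{1/8}$ in place of $\delta$. It remains to take $\eb$ small and $R$ large.
\end{proof}

As a first application, we replace the small exponent $\kappa$ in \eqref{1.hold} by an exponent which is as close to one as we wish.

\begin{lemma}\label{Lem.hold}
Under the assumptions of Theorem \ref{Th.Gamma},
\begin{equation}\label{2.hold}
\|\Gamma(t,\cdot;s,y)-\Gamma(t,\cdot;s,y')\|_1\le C\big(|y-y'|/\sqrt{t-s}\big)^\theta.
\end{equation}
\end{lemma}
\begin{proof}
Restarting the solution at time $s$, we may assume that $s=0$. We may also assume that $\sqrt t\ge d:=|y-y'|>0$. Let $\Sigma$ be the difference of the two kernels in the variables centred at $y$. It has zero mean, and \eqref{1.gauss} gives $\|\Sigma\|_Y\le C$ at $t=d^2$. We apply Lemma \ref{Lem.en} with $\Phi=0$. Since $|U|\le C$, the right-hand side of \eqref{1.en} is at most $C\|\Sigma\|_YD(\Sigma)^{1/2}$. Thus, at all times,
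\begin{equation}\label{2.crude}
\frac d{d\tau}\|\Sigma\|_Y^2\le C\|\Sigma\|_Y^2.
\end{equation}
Take $\lambda:=|\xi|+\delta_y$ and $\delta\in(0,1)$ such that $C_0\delta\le1-\theta$. Let $\eb$, $R$ be given by Proposition \ref{Prop.str}, with $M+1$ in place of $M$, and intersect the gaps of Lemma \ref{Lem.gap} with $(d,\infty)$. The point $y$ is heavy for each of the resulting gaps, so we may take $z_1=y$. Whenever \eqref{2.good} holds, Lemma \ref{Lem.en} together with \eqref{2.str} and \eqref{1.poin} gives
$$
\frac d{d\tau}\|\Sigma\|_Y^2\le-2\theta D(\Sigma)\le-\theta\|\Sigma\|_Y^2.
$$
The remaining values of $\tau\ge\log d^2$ form a set of measure at most $4J\log R\le C$, and there we use \eqref{2.crude}. Hence $\|\Sigma\|_Y^2\le C(d^2/t)^\theta$, which implies \eqref{2.hold}.
\end{proof}

\begin{cor}\label{Cor.sm}
Let $k(\sigma):=\sigma^{\theta/2}(1-\sigma)^{-3/4}$. Then, for $0<s<t$,
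\begin{equation}\label{2.sm}
\|\Gamma(t,0)f\|_{(t)}\le CN_{\sqrt t}(f),\qquad\|\Gamma(t,s)\Div F\|_{(t)}\le Cs^{-1/2}k(s/t)\|F\|_1.
\end{equation}
\end{cor}
\begin{proof}
Let $\|\varphi\|_\infty\le1$ and $\varphi(s):=\Gamma(t,s)^*\varphi$. Then $|\varphi(s)|\le1$, and by \eqref{2.hold} the $C^\theta$-seminorm of $\varphi(s)$ is at most $C(t-s)^{-\theta/2}$. In particular, $C^{-1}\varphi(0)\in\H_{\sqrt t}$. This proves the first estimate for the $L^1$-norm.

Next, put $l:=\min\{s,(t-s)/2\}$ and $s':=s+l$. The function $\varphi(\cdot)$ solves the backward equation $-\Dt\varphi-u\cdot\nabla\varphi=\Delta\varphi$, and $|u|\le Cs^{-1/2}$ on $[s,s']$. By the Duhamel formula for the heat equation, for $\sigma\in[s,s')$,
$$
\|\nabla\varphi(\sigma)\|_\infty\le C(s'-\sigma)^{(\theta-1)/2}(t-s)^{-\theta/2}+Cs^{-1/2}\int_\sigma^{s'}(\sigma'-\sigma)^{-1/2}\|\nabla\varphi(\sigma')\|_\infty\,d\sigma'.
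$$
Since $l\le s$, the singular Gronwall lemma \cite[Lemma 7.1.1]{He}, applied after rescaling time by $s$, gives
$$
\|\nabla\varphi(s)\|_\infty\le Cl^{(\theta-1)/2}(t-s)^{-\theta/2}\le Cs^{-1/2}(s/t)^{\theta/2}(1-s/t)^{-1/2}.
$$
By duality, this proves the second estimate for the $L^1$-norm. To get the $L^{4/3}$-bounds, we use the $L^1$-bounds up to the midpoint of the time interval and \eqref{1.nash} afterwards.
\end{proof}

\section{The unforced equation: mass-to-Lipschitz estimates}\label{s.lip}
Both the first and the second differences of $S(t)$ solve a linear equation of the form
\begin{equation}\label{3.lin}
\Dt w+\Div(\wt uw+v\omega)-\Delta w=\Div F,\qquad v=K*w.
\end{equation}
Here $\omega=S(t)\xi$ and $\wt u=K*S(t)\wt\xi$ come from two solutions which need not be close to each other. The next proposition is the central estimate of the paper.

\begin{prop}\label{Prop.lin}
Let $\xi,\wt\xi\in\W$ and $\|\xi\|,\|\wt\xi\|\le M$. Let $w$ and $F$ be smooth in $t\ge0$ with values in $\W$ and satisfy \eqref{3.lin}. Assume that
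$$
N_{\sqrt t}(w(0))+t^{1/2}\|F(t)\|_1\le e(t),\qquad t>0,
$$
where $e(t)>0$ is non-increasing and $t^{\gamma/2}e(t)$ is non-decreasing. Then, for all $t,r>0$,
\begin{equation}\label{3.main}
\|w(t)\|_{(t)}\le Ce(t),\qquad N_r(w(t))\le Ce(r^2).
\end{equation}
\end{prop}
\begin{proof}
We put $A(0):=0$ and $A(T):=\sup_{0<t\le T}\|w(t)\|_{(t)}/e(t)$. This quantity is finite for $T<\infty$, and our goal is to bound it uniformly. We will often use that
\begin{equation}\label{3.env}
e(s)\le(t/s)^{\gamma/2}e(t)\quad\text{for }s\le t,\qquad\int_0^1k(\sigma)\sigma^{-\gamma/2}\frac{d\sigma}\sigma<\infty.
\end{equation}

\emph{Step 1. Splitting at a given time.} Let $\wt\Gamma$ be the evolution operator with drift $\wt u$. For $t\ge T_1\ge0$, we have
\begin{equation}\label{3.duh}
w(t)=w_*(t)-\int_{T_1}^t\wt\Gamma(t,s)\Div(v\omega)\,ds,
\end{equation}
where
$$
w_*(t):=\wt\Gamma(t,0)w(0)+\int_0^t\wt\Gamma(t,s)\Div F\,ds-\int_0^{T_1}\wt\Gamma(t,s)\Div(v\omega)\,ds.
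$$
By \eqref{1.bs} and \eqref{1.apr}, $s^{1/2}\|v\omega(s)\|_1\le C\|w(s)\|_{(s)}$. Therefore, \eqref{2.sm} and \eqref{3.env} give
\begin{equation}\label{3.star}
\|w_*(t)\|_{(t)}\le C(1+A(T_1))e(t),\qquad t\ge T_1.
\end{equation}

\emph{Step 2. Short intervals.} In the same way, the $\|\cdot\|_{(t)}$-norm of the integral in \eqref{3.duh} is at most
$$
CA(t)e(t)\int_{T_1/t}^1k(\sigma)\sigma^{-\gamma/2}\frac{d\sigma}\sigma.
$$
This does not exceed $\frac12A(t)e(t)$ if $t\le cT_1$, where $c=c(M,\gamma)>1$ is close enough to one. Thus,
\begin{equation}\label{3.short}
1+A(cT_1)\le C(1+A(T_1)),\qquad T_1>0.
\end{equation}

\emph{Step 3. Long intervals.} Let $\lambda:=|\xi|+|\wt\xi|$. This measure has no atoms and its mass is at most $2M$. Take a small $\delta>0$, to be fixed below, and the corresponding $\eb$, $R$ from Proposition \ref{Prop.str}. The proposition applies to both solutions with the same clusters. Let $(a,b)$ be a gap, let $T_1:=R^2a^2$, and let $T_2$ be finite with $T_1<T_2\le b^2/R^2$. We claim that
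\begin{equation}\label{3.long}
1+A(T_2)\le C(1+A(T_1)).
\end{equation}
The constants in the derivation below are independent of $\delta$, $\eb$, $R$ and $n$.

According to \eqref{2.split} and \eqref{3.duh}, on $[T_1,T_2]$ we have
$$
w=w_*+\sum_{i=0}^nw_i,\qquad w_i(t):=-\int_{T_1}^t\wt\Gamma(t,s)\Div(v\omega_i)\,ds.
$$
The first estimate in \eqref{2.str} gives $s^{1/2}\|v\omega_0\|_1\le C\delta\|w\|_{(s)}$, and so
\begin{equation}\label{3.zero}
\|w_0(t)\|_{(t)}\le C\delta A(T_2)e(t).
\end{equation}
For $i\ge1$, let $\Sigma_i$ be the function $w_i$ in the variables centred at $z_i$, and let $\wt U$, $V$ be the fields $\wt u$, $v$ in these variables. Then
$$
\partial_\tau\Sigma_i+\Div(\wt U\Sigma_i)=\L\Sigma_i-\Div(\Omega_iV),\qquad\Sigma_i\big|_{t=T_1}=0.
$$
Lemma \ref{Lem.en} applies, since $V$ is bounded and $|\Omega_i|\le CG^{3/4}$. We put
$$
Z:=\sum_{i=1}^n\sup_{t\in[T_1,T_2]}\frac{\|\Sigma_i\|_Y}{e(t)}<\infty,\qquad\Lambda:=1+A(T_1)+\delta A(T_2)+\delta Z.
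$$
Let $g:=\Sigma_i/G$ and $H_i:=\Omega_i-\alpha_iG$. The source term in \eqref{1.en} equals
\begin{equation}\label{3.source}
\alpha_i\int G\,(K*\Sigma_i)\cdot\nabla g\,dX+\alpha_i\int G\,(V-K*\Sigma_i)\cdot\nabla g\,dX+\int H_iV\cdot\nabla g\,dX.
\end{equation}
After integration by parts, the first term becomes $\frac{\alpha_i}2\int\Sigma_i\,X\cdot(K*\Sigma_i)\,dX$, which vanishes by \eqref{1.bs}. By \eqref{2.str}, the third term is at most
$$
\|G^{-1/2}H_i\|_4\|V\|_4D(\Sigma_i)^{1/2}\le Cm_i\,\delta A(T_2)e(t)\,D(\Sigma_i)^{1/2}.
$$
The second term is at most $m_i\|G^{1/2}(V-K*\Sigma_i)\|_2D(\Sigma_i)^{1/2}$. The velocities generated by $w_*$ and $w_0$ contribute at most $C(\|w_*\|_{(t)}+\|w_0\|_{(t)})$ to this weighted norm, by the H\"older inequality and \eqref{1.bs}.

It remains to consider $w_j$, where $j\ge1$ and $j\ne i$. In the variables centred at $z_i$, it is a translate of $\Sigma_j$ by a vector $X_j$ with $|X_j|\ge R/2$. Split it as $\Sigma'+\Sigma''$, where $\Sigma'$ is its restriction to $\{|X-X_j|\le R/4\}$. Then $\|K*\Sigma''\|_4\le C\|\Sigma''\|_{4/3}\le CR^{-1}\|\Sigma_j\|_Y$. On $\{|X|\le R/8\}$ we have $|K*\Sigma'|\le CR^{-1}\|\Sigma_j\|_1$. On the complement of this disc, the $L^4$-norm of $G^{1/2}$ is at most $C/R$, while $\|K*\Sigma'\|_4\le C\|\Sigma_j\|_Y$. Altogether,
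$$
\|G^{1/2}K*(\Sigma'+\Sigma'')\|_2\le CR^{-1}\|\Sigma_j\|_Y\le C\delta\|\Sigma_j\|_Y.
$$
Summing over $j$ and using \eqref{3.star} and \eqref{3.zero}, we see that \eqref{3.source} is at most $Cm_i\Lambda e(t)D(\Sigma_i)^{1/2}$.

By the last estimate in \eqref{2.str}, applied to $\wt\xi$, the drift term in \eqref{1.en} is at most $C_0\delta D(\Sigma_i)$. If $2C_0\delta\le1-\theta$, the Young inequality and \eqref{1.poin} now give
$$
\frac d{d\tau}\|\Sigma_i\|_Y^2\le-2\theta D(\Sigma_i)+Cm_i^2\Lambda^2e(t)^2\le-\theta\|\Sigma_i\|_Y^2+Cm_i^2\Lambda^2e(t)^2.
$$
We integrate this inequality using \eqref{3.env} and $\theta>\gamma$, and get $\|\Sigma_i\|_Y\le Cm_i\Lambda e(t)$. Since $\sum_im_i\le2M$, it follows that $Z\le C\Lambda$. Finally, $\|w_i\|_{(t)}\le C\|\Sigma_i\|_Y$, so \eqref{3.star} and \eqref{3.zero} yield
$$
A(T_2)+Z\le C\big(1+A(T_1)\big)+C\delta\big(A(T_2)+Z\big).
$$
We fix $\delta=\delta(M,\gamma)$ so small that the last term can be absorbed, and \eqref{3.long} follows. This also fixes $\eb$ and $R$.

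\emph{Step 4. Conclusion.} Let $a_0,\dots,a_J$ be as in Lemma \ref{Lem.gap}. The half-line $t>0$ is covered by at most $J$ intervals $[R^2a_{k-1}^2,a_k^2/R^2]$ and by the intervals $[a_k^2/R^2,R^2a_k^2]$, $1\le k<J$. To the former we apply \eqref{3.long}; the first of them starts at $T_1=0$. Each of the latter is crossed in a bounded number of steps \eqref{3.short}. Since $J\le C$, we get $A\le C$, which is the first estimate in \eqref{3.main}.

For $t\ge r^2$, the second estimate follows from the first one. Let $t<r^2$. We regard \eqref{3.lin} as the heat equation with the source $\Div(F-\wt uw-v\omega)$. By \eqref{1.apr} and the first estimate, for $s\le t$,
$$
\|(F-\wt uw-v\omega)(s)\|_1\le Cs^{-1/2}e(s)\le Cs^{-(1+\gamma)/2}r^\gamma e(r^2).
$$
The set $\H_r$ is invariant under $e^{t\Delta}$. Testing the Duhamel formula with $\varphi\in\H_r$ and using \eqref{1.grad}, we obtain
$$
N_r(w(t))\le e(r^2)+Ce(r^2)\int_0^t(t-s)^{(\gamma-1)/2}s^{-(1+\gamma)/2}\,ds.
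$$
The integral is finite and independent of $t$, and the proposition is proved.
\end{proof}

\begin{cor}\label{Cor.dif}
Let $\xi,\wt\xi,h\in\W$ and $\|\xi\|,\|\wt\xi\|,\|h\|\le M$. Then, for all $t,r>0$,
\begin{gather}
\|S(t)\wt\xi-S(t)\xi\|_{(t)}\le CN_{\sqrt t}(\wt\xi-\xi),\qquad N_r\big(S(t)\wt\xi-S(t)\xi\big)\le CN_r(\wt\xi-\xi),\label{3.first}\\
N_r\big([S(t)(\wt\xi+h)-S(t)\wt\xi]-[S(t)(\xi+h)-S(t)\xi]\big)\le C\|h\|\,N_r(\wt\xi-\xi).\label{3.second}
\end{gather}
\end{cor}
\begin{proof}
We may assume that $\xi\ne\wt\xi$ and $h\ne0$. The function $w:=\wt\omega-\omega$ solves \eqref{3.lin} with $F=0$. Thus, \eqref{3.first} follows from Proposition \ref{Prop.lin} with $e(t)=N_{\sqrt t}(\wt\xi-\xi)$.

Let us mark by the index $h$ the objects which correspond to the data $\xi+h$ and $\wt\xi+h$. The second difference $z:=w_h-w$ vanishes at $t=0$ and solves
$$
\Dt z+\Div\big(\wt u_hz+(K*z)\omega_h\big)-\Delta z=\Div F,\qquad F:=-(\wt u_h-\wt u)w-v(\omega_h-\omega).
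$$
By \eqref{1.bs} and \eqref{3.first}, $t^{1/2}\|F(t)\|_1\le C\|h\|N_{\sqrt t}(\wt\xi-\xi)$. We take the right-hand side as $e(t)$ and apply Proposition \ref{Prop.lin} once more, with $2M$ in place of $M$.
\end{proof}

\section{The measure driven equation: well-posedness}\label{s.f}
We start with solutions driven by impulses. Given a time step $l>0$ and $h_1,\dots,h_n\in\W$, define
\begin{equation}\label{4.kick}
\zeta_0:=0,\qquad\zeta_k:=S(l)\zeta_{k-1}+h_k.
\end{equation}
Applying \eqref{3.first} at each step would produce the useless factor $C^n$. The telescoping formula, which we use as in \cite{SZ}, avoids this.

\begin{lemma}\label{Lem.kick}
Let $\zeta_k$ and $\wt\zeta_k$ be generated by the impulses $h_k$ and $\wt h_k$. Assume that $\sum_k\|h_k\|\le M$ and $\max_k\|\wt\zeta_k\|\le M$. Then
\begin{equation}\label{4.disc}
N_r(\zeta_n-\wt\zeta_n)\le C\sum_{k=1}^nN_r(h_k-\wt h_k),
\end{equation}
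where $C$ is independent of $n$, $l$ and $r$.
\end{lemma}
Note that no bound for $\sum_k\|\wt h_k\|$ is required. This will be essential for uniqueness.
\begin{proof}
Put $p_k:=S(l)\zeta_{k-1}$ and $S_k:=S((n-k)l)$. Since $S_kp_k=S_{k-1}\zeta_{k-1}$, we have
$$
\zeta_n=\sum_{k=1}^n\big[S_k(p_k+h_k)-S_kp_k\big].
$$
Subtracting the same formula for $\wt\zeta_n$, we get
\begin{multline*}
\zeta_n-\wt\zeta_n=\sum_{k=1}^n\Big\{\big[S_k(p_k+h_k)-S_kp_k\big]-\big[S_k(\wt p_k+h_k)-S_k\wt p_k\big]\Big\}\\
+\sum_{k=1}^n\big[S_k(\wt p_k+h_k)-S_k(\wt p_k+\wt h_k)\big].
\end{multline*}
All arguments of $S_k$ have norm at most $2M$, because $\wt p_k+\wt h_k=\wt\zeta_k$. Let $d_k:=N_r(\zeta_k-\wt\zeta_k)$. By \eqref{3.first}, $N_r(p_k-\wt p_k)\le Cd_{k-1}$. Hence, by Corollary \ref{Cor.dif},
$$
d_n\le C\sum_{k=1}^n\|h_k\|d_{k-1}+C\sum_{k=1}^nN_r(h_k-\wt h_k).
$$
The same is true with any smaller index in place of $n$, and the discrete Gronwall inequality gives \eqref{4.disc}.
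\end{proof}

We now show that every weak solution is a limit of such sequences. Given $t>0$, $\eb>0$ and $n\ge1$, let $l:=t/n$ and $I_k:=[(k-1)l,kl)$. We denote by $\zeta^{\eb,n}(t;\mu)$ the last term of the sequence \eqref{4.kick} with the impulses $h_k=\rho_\eb*\mu_{I_k}$.

\begin{prop}\label{Prop.cons}
Let $\omega$ be a weak solution on $[0,T)$ with an exponent $q\in(\frac43,2)$, and let $\frac4q-2<\gamma<1$. Then, for all $t\in(0,T)$ and $r>0$,
\begin{equation}\label{4.cons}
\lim_{\eb\to0}\limsup_{n\to\infty}N_r\big(\omega(t)-\zeta^{\eb,n}(t;\mu)\big)=0.
\end{equation}
\end{prop}
\begin{proof}
Let $M$ bound both $\|\mu\|$ and $\|\omega\|_{L^\infty(0,T;L^1)}$. Put $\omega_\eb:=\rho_\eb*\omega$, $u_\eb:=\rho_\eb*u$ and $\mathcal N(f):=\Delta f-\Div(fK*f)$. By \eqref{1.rep},
\begin{equation}\label{4.moll}
\omega_\eb(t)=\rho_\eb*\mu_{[0,t)}+\int_0^t\big(\mathcal N(\omega_\eb)+\Div E_\eb\big)\,ds,\qquad E_\eb:=u_\eb\omega_\eb-\rho_\eb*(u\omega).
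\end{equation}
We estimate the commutator in the manner of \cite{CET}. We have
$$
E_\eb(x)=\int\rho_\eb(x-y)\big(u_\eb(x)-u(y)\big)\omega(y)\,dy.
$$
Since $\Div u_\eb=0$, the function $\Div E_\eb$ is given by the same formula with $\nabla\rho_\eb$ in place of $\rho_\eb$. Define $p\in(1,2)$ by $\frac1p=2-\frac2q$, and put $\vartheta:=\frac2p-1=3-\frac4q$. By homogeneity, $\|K(\cdot+y)-K\|_p=C_q|y|^\vartheta$. The Young inequality then gives $\|u(\cdot+y)-u\|_{q'}\le C_q|y|^\vartheta\|\omega\|_q$, where $q'$ is the conjugate exponent. Consequently,
$$
\|E_\eb\|_1+\eb\|\Div E_\eb\|_1\le C_q\eb^\vartheta\|\omega\|_q^2.
$$
Writing $\varphi\in\H_r$ as $(\varphi-\rho_\eb*\varphi)+\rho_\eb*\varphi$ and using \eqref{1.grad}, we obtain
\begin{equation}\label{4.com}
\int_0^tN_r(\Div E_\eb)\,ds\le C_qr^{-\gamma}\eb^{\gamma+\vartheta-1}\|\omega\|^2_{L^2(0,T;L^q)}.
\end{equation}
By our choice of $\gamma$, the exponent $\gamma+\vartheta-1$ is positive.

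We now regard $\wt\zeta_k:=\omega_\eb(kl)$ as a sequence of the form \eqref{4.kick}, with $\wt h_k:=\wt\zeta_k-S(l)\wt\zeta_{k-1}\in\W$. Then $\|\wt\zeta_k\|\le M$, and \eqref{4.moll} gives
$$
\wt h_k-h_k=\int_{I_k}\Div E_\eb\,ds+\int_{I_k}\Big(\mathcal N(\omega_\eb(s))-\mathcal N\big(S(s-(k-1)l)\wt\zeta_{k-1}\big)\Big)\,ds.
$$
Let $\eb$ be fixed and $l\le1$. The function $\omega_\eb$ is bounded in $\W$. By \eqref{1.rep}, it has finite variation in time with values in $W^{3,1}$; let $\operatorname{var}_k$ be its variation over $\bar I_k$. The map $\mathcal N$ is Lipschitz from bounded subsets of $W^{3,1}$ to $L^1$, and $\|S(\sigma)f-f\|_{W^{3,1}}=O(\sigma)$ uniformly on bounded subsets of $\W$. Therefore, the $L^1$-norm of the last integral is at most $C'l(l+\operatorname{var}_k)$, where $C'$ depends on $\eb$ and $\omega$, but not on $n$ or $k$. The sum of these bounds over $k$ tends to zero as $n\to\infty$. Thus, Lemma \ref{Lem.kick} gives
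$$
\limsup_{n\to\infty}N_r\big(\omega_\eb(t)-\zeta^{\eb,n}(t;\mu)\big)\le C\int_0^tN_r(\Div E_\eb)\,ds.
$$
Together with \eqref{4.com} and \eqref{1.mol}, this proves \eqref{4.cons}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th0.wp}]
\emph{Uniqueness.} Two weak solutions with the same $\mu$ belong to $L^2(0,T;L^q)$ for a common $q\in(\frac43,2)$. For $\gamma$ close enough to one, Proposition \ref{Prop.cons} represents both of them as the limit of the same approximations. Hence they coincide.

\emph{Existence.} Let $\mu^n:=\sum_{k\ge1}\delta_{k/n}\otimes h_k^n$, where $h_k^n:=\rho_{1/n}*\mu_{[(k-1)/n,k/n)}$. Then $\mu^n\to\mu$ in the sense of distributions. Let $\omega^n$ be the corresponding piecewise smooth solution, and let $\Gamma^n$ be the evolution operator with drift $u^n=K*\omega^n$. By linearity,
$$
\omega^n(t)=\sum_{k/n<t}\Gamma^n(t,k/n)h_k^n.
$$
Hence $\omega^n$ satisfies \eqref{0.mass}. By \eqref{1.nash} and the Minkowski inequality, it is also bounded in $L^2(0,T;L^q)$ for all $q<2$ and $T<\infty$. In particular, $u^n\omega^n$ is bounded in $L^1((0,T)\times\R^2)$. The equation then shows that, for every test function $\chi$, the functions $t\mapsto\int\omega^n(t)\chi\,dx$ have uniformly bounded variation on $[0,T]$. By the Helly theorem, we may pass to a subsequence such that $\omega^n(t)\to\omega(t)$ weakly star in $\M$ for every $t$, and $\omega^n\to\omega$ weakly in $L^2(0,T;L^q)$.

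For every $\sigma>0$, we can write $K=K_0+K_1+K_2$, where $K_0\in C_0^\infty$ and $\|K_1\|_{12/7}+\|K_2\|_4\le\sigma$. The functions $K_0*\omega^n$ converge pointwise and boundedly. Moreover,
$$
\|(K_1+K_2)*\omega^n\|_4\le\sigma\big(\|\omega^n\|_{3/2}+\|\omega^n\|_1\big).
$$
Thus, $u^n\to K*\omega$ strongly in $L^2(0,T;L^4_{loc})$, which allows us to pass to the limit in $u^n\omega^n$. So, $\omega$ is a weak solution with the stated integrability. Estimate \eqref{0.mass} holds for almost all $t$, and by left-continuity it holds for the representative \eqref{1.rep} at all $t$.

\emph{Stability.} The solutions belong to $L^2(0,T;L^q)$ for every $q<2$, so \eqref{4.cons} holds for every $\gamma\in(0,1)$. Let $\|\mu\|,\|\wt\mu\|\le M$. We apply Lemma \ref{Lem.kick} to $\zeta^{\eb,n}(t;\mu)$ and $\zeta^{\eb,n}(t;\wt\mu)$, use \eqref{1.mol} and pass to the limit. This gives
\begin{equation}\label{4.stab}
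N_r(\omega(t)-\wt\omega(t))\le C\sup\sum_kN_r(\mu_{I_k}-\wt\mu_{I_k}),
\end{equation}
where the supremum is taken over all finite partitions of $[0,t)$ into intervals. The right-hand side is at most $C\|\mu-\wt\mu\|$, and $C$ is independent of $r$ and $t$. Taking $\gamma=\frac12$ and letting $r\to0$, we arrive at \eqref{0.lip}.
\end{proof}

For $\xi\in\M$ and $t>0$, we now denote by $S(t)\xi$ the weak solution with $\mu=\delta_0\otimes\xi$. By uniqueness, it agrees with the classical solution when $\xi\in\W$. It also agrees with the solution of \cite{GG}, which satisfies $\|\omega(t)\|_q\le Ct^{-1+1/q}$ and is therefore a weak solution.

\begin{proof}[Proof of Theorem \ref{Th0.weak}]
By \eqref{4.stab} and \eqref{1.mol}, $S(t)(\rho_\eb*\xi)\to S(t)\xi$ in every norm $N_r$ as $\eb\to0$. We apply the first estimate in \eqref{3.first} to the mollified data and use \eqref{1.mol} again. In the limit we get $N_r(S(t)\xi-S(t)\wt\xi)\le CN_{\sqrt t}(\xi-\wt\xi)$ for every $r>0$, and it remains to let $r\to0$.
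\end{proof}

\section{The measure driven equation: convergence to the Oseen vortex}\label{s.as}
\begin{proof}[Proof of Theorem \ref{Th0.os}]
Let $\|\mu\|\le M$, and let $\mathcal I$ be the integral in \eqref{0.os}. Observe that $|\mu|([t/2,\infty)\times\R^2)\le2\mathcal I$.

We compare $\omega$ with the flow obtained by moving all sources to the origin. Let $\bar\mu(I):=\mu(I\times\R^2)$ and $\wt\mu:=\bar\mu\otimes\delta_0$. The function
$$
\wt\omega(t):=\int_{[0,t)}G_{t-s}\,d\bar\mu(s)
$$
solves the heat equation with the source $\wt\mu$ and has the integrability required in Definition \ref{Def.sol}. It is radial, so $\Div(\wt u\wt\omega)=0$. Thus, it is the weak solution of \eqref{eq} with the right-hand side $\wt\mu$. Since $\|G_{t-s}-G_t\|_1\le Cs/t$ for $s\le t/2$, we have
\begin{equation}\label{5.rad}
\|\wt\omega(t)-\alpha G_t\|\le C\mathcal I.
\end{equation}
Next, for every interval $I$,
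$$
N_r(\mu_I-\wt\mu_I)=\sup_{\varphi\in\H_r}\int\big(\varphi(y)-\varphi(0)\big)\,d\mu_I(y)\le\int_{I\times\R^2}\min\big\{2,(|y|/r)^\gamma\big\}\,d|\mu|.
$$
Therefore, \eqref{4.stab} with $r=\sqrt{t/2}$ and Theorem \ref{Th0.weak} give
\begin{equation}\label{5.mid}
\|S(t/2)\omega(t/2)-S(t/2)\wt\omega(t/2)\|\le CN_{\sqrt{t/2}}\big(\omega(t/2)-\wt\omega(t/2)\big)\le C\mathcal I.
\end{equation}
Finally, $\omega(t/2+\cdot)$ is the weak solution whose right-hand side is the sum of $\delta_0\otimes\omega(t/2)$ and the shifted restriction of $\mu$ to $[t/2,\infty)\times\R^2$. By \eqref{0.mass}, this sum has total variation at most $M$. Estimate \eqref{0.lip} then yields
$$
\|\omega(t)-S(t/2)\omega(t/2)\|\le C|\mu|([t/2,\infty)\times\R^2)\le C\mathcal I,
$$
and the same is true for $\wt\omega$. Combining these bounds with \eqref{5.rad} and \eqref{5.mid}, we get \eqref{0.os}. The integral $\mathcal I$ tends to zero as $t\to\infty$ by dominated convergence, and the theorem is proved.
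\end{proof}

\begin{rem}
Two Oseen vortices of unit circulation whose centres are at distance $d\le\sqrt t$ differ in $L^1$ by a quantity of order $d/\sqrt t$. So, \eqref{0.os} fails for $\gamma>1$, and the range of exponents is optimal up to the endpoint $\gamma=1$. Our proof does not reach this endpoint, nor the endpoint $q=4/3$ in Definition \ref{Def.sol}. We have not tried to optimize the growth of the functions $Q$ and $Q_\gamma$.
\end{rem}

\end{document}
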